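\documentclass{article}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}
\title{The entropy of eigenfunctions on manifolds without conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We settle the question whether, on a closed manifold without conjugate points, the entropy of a semiclassical measure is at least half the sum of its positive Lyapunov exponents. The inequality holds in every dimension if the Green bundles are continuous, in particular on all manifolds of nonpositive curvature. The proof rests on a bound for the entropy gain of several channels. In general the inequality is false: we construct a smooth surface without conjugate points on which a sequence of eigenfunctions concentrates entirely on one hyperbolic closed geodesic.
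\end{abstract}

\section{Introduction}

Let $M$ be a closed smooth Riemannian manifold of dimension $d\ge2$. A \textit{semiclassical measure} is a weak limit $\mu$, as $h\to0$, of the phase space distributions of normalized eigenfunctions, $-h^2\Delta\psi=\psi$. It is a probability measure on the unit tangent bundle $SM$, invariant under the geodesic flow $\varphi_t$ \cite{zw}. Denote by $h_{KS}(\mu)$ its Kolmogorov--Sinai entropy and by $\chi(\mu)$ the integral of the sum of the positive Lyapunov exponents. For Anosov flows Anantharaman \cite{an} proved $h_{KS}(\mu)>0$, and Anantharaman and Nonnenmacher \cite{ann} conjectured that
\begin{equation}\label{AN}
h_{KS}(\mu)\ge\tfrac12\chi(\mu).
\end{equation}
The closest results are the following (see also the survey \cite{no}):
\begin{enumerate}
\item on Anosov manifolds $h_{KS}(\mu)\ge\chi(\mu)-\frac{d-1}{2}\lambda_{\max}$, where $\lambda_{\max}$ is the maximal expansion rate \cite{akn}; a related bound holds on locally symmetric spaces \cite{as};
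\item (\ref{AN}) holds on Anosov surfaces \cite{r1} and on surfaces of nonpositive curvature \cite{r2}.
\end{enumerate}

Does (\ref{AN}) extend to manifolds without conjugate points? Rivi\`ere \cite{r2} records this question, attributing it to Anantharaman and Nonnenmacher, and leaves it open even for surfaces. The obstacle he identifies is that the Green bundles, which replace the stable and unstable bundles, can be discontinuous \cite{bbb}.

We show that this obstacle is real and that it is the only one. If the Green bundles are continuous, then (\ref{AN}) holds in every dimension, with no assumption of hyperbolicity (Proposition \ref{P2}). Without continuity there is a counterexample with $h_{KS}(\mu)=0$ and $\chi(\mu)=1$ (Proposition \ref{P3}). Our tool is Proposition \ref{P1}, which for one channel in finite dimensions gives Holevo's bound \cite{ho}
\begin{equation}\label{HO}
H(\Phi[\rho])-H(\rho)\ge-\log\|\Phi[I]\|
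\end{equation}
for the gain of von Neumann entropy in a channel $\Phi$. He obtains it by comparison with the infinite temperature state, and identifies the right side for Gaussian channels with the logarithm of a Jacobian. We apply Proposition \ref{P1} to a long sequence of measurements.

\section{Lower bound for the entropy gain of several channels}

Let $\rho$ be a density operator of finite rank with support projection $\Pi$, and let $\Phi_1,\dots,\Phi_n$ be channels with finite-dimensional outputs. Choose orthonormal bases in which $\Phi_k[\rho]=\sum_\omega p_{k\omega}|e_{k\omega}\rangle\langle e_{k\omega}|$, and put $M_{k\omega}=\Phi_k^*[|e_{k\omega}\rangle\langle e_{k\omega}|]$.

\begin{proposition}\label{P1}
Let the real numbers $u_{k\omega}$ and $C$ satisfy
$$\|M_{n\omega_n}\cdots M_{1\omega_1}\Pi\|_1\le C\exp\Big(-\sum_k u_{k\omega_k}\Big)$$
for all $\omega_1,\dots,\omega_n$. Then
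\begin{equation}\label{EG}
\sum_{k=1}^nH(\Phi_k[\rho])-H(\rho)\ge\sum_{k,\omega}p_{k\omega}u_{k\omega}-\log C .
\end{equation}
\end{proposition}

\textbf{Remarks} 1. For $n=1$ we have $\|M_{1\omega}\Pi\|_1\le\langle e_{1\omega}|\Phi_1[I]|e_{1\omega}\rangle$, so the choice $u=0$ gives (\ref{HO}) in this setting. For larger $n$ every channel acts on the same undisturbed state, and $\log C$ is paid only once.

2. Interpolation enters as in the uncertainty relation of Maassen and Uffink \cite{mu}, whose weighted form for two measurements is the tool of \cite{ann}. Its use for a product of many factors comes from Sutter, Berta and Tomamichel \cite{sbt}.

\textit{Proof.} We join $\rho$ to its infinite temperature limit $\Pi$ by the powers $\rho^{1-z}$, taken on the support. Put
$$G_k(z)=\sum_{\omega:\,p_{k\omega}>0}(p_{k\omega}e^{u_{k\omega}})^zM_{k\omega},\qquad f(z)=\mathrm{Tr}\,G_n(z)\cdots G_1(z)\rho^{1-z}.$$
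The function $f$ is entire and bounded for $0\le\mathrm{Re}\,z\le1$. For imaginary $z$ the operator $G_k(z)$ is the image of a contraction under the unital completely positive map $\Phi_k^*$, so $|f(z)|\le1$. For $\mathrm{Re}\,z=1$, expanding the product gives $|f(z)|\le C\sum p_{1\omega_1}\cdots p_{n\omega_n}=C$. By the three lines theorem $|f(x)|\le C^x$ on $[0,1]$.

If $p_{k\omega}=0$, then $M_{k\omega}\Pi=0$. Hence $G_k(0)\Pi=\Pi G_k(0)=\Pi$, so that $f(0)=1$ and
$$f'(0)=H(\rho)+\sum_{k,\omega}p_{k\omega}(\log p_{k\omega}+u_{k\omega}).$$
The inequality $f'(0)\le\log C$ is (\ref{EG}). $\square$

\section{The case of continuous Green bundles}

Let $M$ have no conjugate points. For $v\in SM$ let $S_t(v)$ be the shape operator, acting on $v^\perp$, of the sphere of radius $t$ in the universal cover $\tilde M$ with outer normal $v$. As $t\to\infty$ it decreases to a bounded solution $S_\infty(v)$ of the Riccati equation \cite{gr}. The graph of $S_\infty$ is the unstable Green bundle, and continuity of the Green bundles means continuity of $S_\infty$.

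For $y\in\tilde M$ let $r$ be the distance from $y$, let $F_t$ be the flow of $X=\nabla r$, and let $\Theta$ be the volume density in polar coordinates. These are smooth off $y$, and
\begin{equation}\label{TH}
X\log\Theta=\Delta r=\mathrm{tr}\,S_r(X)\ge\mathrm{tr}\,S_\infty(X).
\end{equation}
Fix $r_0>0$. Call a family of functions on subsets of $\{r\ge r_0\}$ \textit{slow} if $|\nabla^kf|\le C_{k,\varepsilon}e^{\varepsilon r}$ for all $k\ge0$ and $\varepsilon>0$, uniformly in $y$ and in the other parameters of the family.

\begin{lemma}\label{L1}
Let $S_\infty$ be continuous. Then $\chi(\mu)=\int\mathrm{tr}\,S_\infty\,d\mu$ for every invariant probability measure $\mu$, and $\log\Theta$ is slow. If a family $f$ is slow and $m$ is fixed, then the family $f\circ F_{-t}$, $t\ge-m$, is slow.
\end{lemma}

We defer the proof to the Appendix. The formula for $\chi$ goes back to \cite{fm}.

\begin{proposition}\label{P2}
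If $M$ has no conjugate points and its Green bundles are continuous, then every semiclassical measure satisfies (\ref{AN}).
\end{proposition}

\textbf{Remarks} 1. The hypothesis holds for manifolds of nonpositive curvature, for manifolds without focal points, and for Anosov manifolds \cite{es,kl}.

2. The main step is the estimate (\ref{DE}) below. For hyperbolic flows estimates of this kind are due to \cite{an,nz}. We follow their WKB scheme, with Lemma \ref{L1} in place of uniform hyperbolicity.

\textit{Proof.} Rescale the metric so that the injectivity radius exceeds $10$. Take finitely many smooth real functions $f_i$ with $\sum f_i^2=1$ and supports of diameter less than $\delta<1$. Put $V_t=\exp(it(h^2\Delta+1)/2h)$ and $A(t)=V_{-t}AV_t$, so that $V_t\psi=\psi$. Fix $m$, and for a word $\omega=(i_0,\dots,i_{m-1})$ let
$$P_\omega=f_{i_{m-1}}(m-1)\cdots f_{i_0}(0),\qquad M_\omega=P_\omega^*P_\omega .$$
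Then $\sum_\omega M_\omega=I$. Say that $v\in SM$ \textit{follows} $\omega$ if its geodesic lies in $\mathrm{supp}f_{i_l}$ at each time $l=0,\dots,m-1$. Put
$$u_\omega=\frac12\inf\Big\{\int_0^m\mathrm{tr}\,S_\infty(\varphi_tv)\,dt:\ v\mbox{ follows }\omega\Big\},$$
and $u_\omega=0$ if there is no such $v$. We claim that for every fixed $\varkappa>0$ and $n=\lfloor\varkappa|\log h|\rfloor$,
\begin{equation}\label{DE}
\|M_{\omega_n}((n-1)m)\cdots M_{\omega_2}(m)M_{\omega_1}\psi\|\le Ch^{-d/2}\exp\Big(-\sum_ku_{\omega_k}\Big),
\end{equation}
with $C$ independent of $h$ and of the words.

We use the standard reproducing formula \cite[Lemma 5.1.3]{so}:
\begin{equation}\label{RF}
\psi(x)=h^{-(d-1)/2}\int_Me^{i\,\mathrm{dist}(x,y)/h}a_h(x,y)\psi(y)\,dy+O_{L^2}(h^\infty).
\end{equation}
Here $a_h$ is bounded in $C^\infty$ and supported where $r_0\le\mathrm{dist}(x,y)\le1$, for some $r_0>0$. Fix $y$ and lift the wave $e^{ir/h}a_h(\cdot,y)$ to $\tilde M$.

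Multiply the product in (\ref{DE}) on the left by $V_T$, $T=nm$. It becomes a succession of evolutions, forward or backward in time, and multiplications by functions $f_i$. The current time $t$ is nonnegative and is never more than $m$ below an earlier value. The number of multiplications and the total duration of the evolutions performed so far are $O(t+m)$.

For a wave $e^{ir/h}\Theta^{-1/2}a$ the Schr\"odinger equation reads
$$(\partial_t+X)a=\frac{ih}2La,\qquad L=\Theta^{1/2}\Delta\Theta^{-1/2}.$$
Take $a=\sum_{j<J}h^ja_j$, with the initial wave assigned to $a_0$. During the evolutions let $(\partial_t+X)a_j=\frac i2La_{j-1}$, $a_{-1}=0$, and at a multiplication replace $a_j$ by $f_ia_j$. All $a_j$ are supported in $t+r_0\le r\le t+1$.

At every stage $a_0$ is the transported initial amplitude times $O(r+m)$ factors $f_i\circ F_{-t'}$ with $t'\ge-m$. These factors are bounded by $1$ and form a slow family, so $a_0$ is slow by the Leibniz rule. By Duhamel's formula $a_j$ is an integral, over a set of length $O(r+m)$, of functions $\pm\frac i2(La_{j-1})\circ F_{-t'}$ multiplied by products of the same kind. Since $L$ preserves slowness, all $a_j$ are slow. In particular $a=O(h^{-1/2})$ for $r\le T+1$.

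Now project the waves to $M$. The truncation leaves an error at most $C_Jh^Je^{CT}$ in $L^2(M)$, with $C$ independent of $J$. For large $J$ this is negligible in (\ref{DE}), because $|u_\omega|\le Cm$.

Since $L$ is local, a point $x$ in the support of the final amplitude lies on a ray from $y$ which follows $\omega_1,\dots,\omega_n$ in succession. By (\ref{TH}), $\Theta(x)\ge c\exp(2\sum u_{\omega_k})$. The bound on the injectivity radius shows that the lift of each visited support is determined by the preceding one. Thus the final support has diameter at most $3$, and the final wave has norm at most $Ch^{-1/2}\exp(-\sum u_{\omega_k})$. Integration over $y$ in (\ref{RF}) proves (\ref{DE}).

Apply Proposition \ref{P1} to $\rho=|\psi\rangle\langle\psi|$ and the channels recording the outcomes of the measurements $\{M_\omega((k-1)m)\}$. All of them have the output distribution $p_\omega=\|P_\omega\psi\|^2$. Therefore
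$$H(p)\ge\sum_\omega p_\omega u_\omega-\frac1n\log(Ch^{-d/2}).$$
By Egorov's theorem $p_\omega\to\bar p_\omega=\int\prod_lf_{i_l}^2\circ\varphi_l\,d\mu$. Letting $h\to0$ and then $\varkappa\to\infty$, we get $H(\bar p)\ge\sum\bar p_\omega u_\omega$.

Two orbits following the same word are $O(\delta)$-close in $SM$ during the time $[0,m-1]$. Continuity of $S_\infty$ and Lemma \ref{L1} then give
$$H(\bar p)\ge\frac m2\chi(\mu)-m\,o_\delta(1)-C,$$
where $C$ depends only on $M$, and $o_\delta(1)\to0$ depends only on $M$ and $\delta$. Let the $f_i^2$ tend to the indicators of a partition of $M$ into sets of diameter less than $\delta$, with boundaries null for the projection of $\mu$. Then $H(\bar p)$ tends to the entropy of the $m$-fold refinement of this partition. Divide by $m$, let $m\to\infty$, and finally let $\delta\to0$. $\square$

\section{The general case}

\begin{proposition}\label{P3}
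The closed orientable surface of genus two has a $C^\infty$ metric without conjugate points with the following property. There are a closed geodesic $\gamma$, near which the curvature is $-1$, and normalized eigenfunctions $\psi_j$ such that $|\psi_j|^2d\mathrm{vol}$ converges weakly to the normalized arc length on $\gamma$. Their semiclassical measures have $h_{KS}(\mu)=0$ and $\chi(\mu)=1$.
\end{proposition}

\textbf{Remarks} 1. Products with flat tori give counterexamples in all dimensions. Concentration on a hyperbolic closed geodesic was known on surfaces of revolution \cite{cp}, which in the closed case have conjugate points.

2. Our surface contains a geodesic with a Jacobi field decaying in both directions, as in \cite{bbb}. We first make cylinders of closed geodesics accumulate on it; strips that are not flat were found by Burns \cite{bu}. To get true eigenfunctions we combine Hassell's method of moving eigenvalues \cite{ha}, spectral averaging \cite{ch}, and a boundary layer like the one in Nonnenmacher's appendix to \cite{al}.

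Put $I_j=[\frac1{2j+1},\frac1{2j}]$ and $Z_j=(\{0\}\cup\bigcup_{i\ge j}I_i)\times\{0\}$, and let $K$ denote the Gauss curvature. The geometry is contained in the following lemma, proved in the Appendix.

\begin{lemma}\label{L2}
The surface of genus two has a metric $g_0$ with a closed geodesic $\gamma$ near which $K=-1$, an annulus $\mathcal C=[-a,a]\times S^1$ on which $g_0=ds^2+J(s,\tau)^2d\tau^2$, and a compact neighborhood $\mathcal N$ of $\gamma$ disjoint from the interior of $\mathcal C$, such that for some $j_0$ the following holds.
\begin{enumerate}
\item For $j\ge j_0$ the segments $\tau=\mathrm{const}\in I_j$ extend to closed geodesics of a common length $L_j$, whose remaining parts lie in $\mathcal N$. They form an immersed cylinder $(\mathbb R/L_j\mathbb Z)\times I_j$ with metric $ds^2+J^2d\tau^2$, $J>0$.
\item The only recurrent geodesic contained in $\mathcal N\cup\{\tau=0\}$ is $\gamma$.
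\item Let $\theta$ be the angle with $\partial_s$. Call $g$ admissible if it lies in a certain $C^2$-neighborhood of $g_0$ and equals $g_0$ near $\mathcal N$. There are a smooth function $\hat e(\tau,\theta)$ and a compact rectangle $R\supset Z_{j_0}$ with this property. For admissible $g$, a geodesic entering at $s=-a$ with data $(\tau,\theta)\in R$ crosses $\mathcal C$ and leaves with some data $(\tau_+,\theta_+)$. Along it the solution of $\dot u+u^2+K=0$ with initial value $1-\hat e(\tau,\theta)$ stays finite and has a final value $u_+$. If
$$D_g(\tau,\theta):=u_++1-\hat e(\tau_+,\theta_+)\ge0\quad\mbox{on }R,$$
then $g$ has no conjugate points.
\item $D_{g_0}\ge0$ on $R$, and $D_{g_0}>0$ off $Z_{j_0}$.
\end{enumerate}
\end{lemma}

\textit{Proof} of Proposition \ref{P3}. Let $Y_j=\mathcal N\cup\{0\le\tau\le\frac1{2j}\}$. Choose smooth functions $0\le\phi_j\le1$ which vanish near $Y_j$ and equal $1$ outside its $1/j$-neighborhood. Say that $g$ is of \textit{type} $j$ if it is admissible, equals $g_0$ near $Y_j$, and $D_g\ge0$ with strict inequality off $Z_j$. Thus $g_0$ is of type $j_0$.

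\textit{Claim.} Every metric $g$ of type $j\ge j_0$ can be approximated in $C^\infty$ by metrics of type $j+1$ having an eigenvalue $E>j$ all of whose normalized eigenfunctions satisfy $\int\phi_j|\psi|^2<1/j$.

Assume the claim. By continuity of spectral projections, all metrics close to the new one also have an eigenfunction $\psi_j$ with eigenvalue above $j$ and $\int\phi_j|\psi_j|^2<1/j$. Iterating with sufficiently small steps, we get a smooth limit metric which has such $\psi_j$ for all $j\ge j_0$. It has no conjugate points, since nonnegativity of the index form passes to the limit. It agrees with $g_0$ to infinite order on $\mathcal N\cup\{\tau=0\}$, and every semiclassical measure of the sequence $\psi_j$ is carried by geodesics in this set. By Poincar\'e recurrence and property 2 it is carried by the two orientations of $\gamma$. This gives the proposition. It remains to prove the claim; we write $\phi=\phi_j$.

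\textit{Allowed perturbations.} Crossings with data near $Z_j$ avoid $\mathrm{supp}\,\phi$. Hence for any sufficiently small $p_0\le1/8$ the metrics $(1+p\phi)g$, $0\le p\le2p_0$, are of type $j$.

Fix $0\le\zeta\in C_c^\infty(-a,a)$ with $\int\zeta=1$. For $\tau\in I_j$ the derivative of $D(\tau,0)$ along the family $(1+\epsilon\zeta(s)v(\tau))g$ at $\epsilon=0$ has the form $d_2v''+d_1v'+d_0v$, with continuous coefficients. Here $d_2>0$: if $v(\tau)=v'(\tau)=0$, the geodesic is unchanged and the curvature on it changes by $-\epsilon\zeta v''/2J^2$. So there is $C_*$ such that the derivative is nonnegative whenever
\begin{equation}\label{CV}
v''\ge C_*(|v|+|v'|)\quad\mbox{on }I_j,
\end{equation}
and positive if the inequality is strict.

Let $v\ge0$ satisfy (\ref{CV}), let $v_1$ satisfy it strictly, and cut both off outside a small neighborhood of $I_j$. Put $B=\zeta v$, $B_1=\zeta v_1$. Then
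\begin{equation}\label{NM}
\big(1+p\phi+E^{-1}(tB+B_1)\big)g,\qquad 0\le p\le2p_0,\quad1\le t\le2,
\end{equation}
is of type $j+1$ for all large $E$. Indeed, $D$ is unchanged near $Z_{j+1}$, increases strictly near $I_j\times\{0\}$, and stays positive elsewhere by compactness.

We choose the remaining parameters in the order $\varepsilon,\delta,\lambda$. Near $I_j$ let $v_1$ be a small positive multiple of $e^{C\tau}$, with $C$ large, so that $|B_1|\le\varepsilon/4$. Fix a closed interval $I'$ inside $I_j$, and near $I_j$ put
$$v(\tau)=\delta^{-2}v^0\big(\mathrm{dist}(\tau,I')/\delta\big),\qquad v^0(x)=e^x\int_0^x(x-y)e^{-1/y}dy .$$
Since $(v^0)''\ge(v^0)'\ge v^0\ge0$, condition (\ref{CV}) holds for small $\delta$. For large $\lambda\in(2\pi/L_j)\mathbb Z$ consider
$$P_{p,t}=-\Delta_g-\lambda^2p\phi-tB-B_1,\qquad0\le p\le p_0,\quad1\le t\le2 .$$

\textit{A quasimode.} On the cylinder of property 1 we have
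$$-J^{1/2}\Delta J^{-1/2}=-\partial_s^2+\mathcal L,\qquad\mathcal L=-\partial_\tau J^{-2}\partial_\tau+q(s,\tau),$$
with smooth real $q$. Let $\bar{\mathcal L}$ be the average of $\mathcal L$ over $s$, and $E_1$ its first Dirichlet eigenvalue on $I'$. Continue the eigenfunction to $I_j$ as a solution of the differential equation, and cut it off between the distances $\delta$ and $2\delta$ from $I'$. Call the result $A_0(\tau)$. Outside $I'$ we have $A_0=O(\delta)$. The function $G=L_j(\bar{\mathcal L}-E_1)A_0$ is $O(\delta^{-1})$ and is supported in the cutoff region, where $v\asymp\delta^{-2}$. Consequently
\begin{equation}\label{BL}
\int G^2v^{-1}d\tau+\int vA_0^2\,d\tau\le C\delta .
\end{equation}

The equation $2i\partial_sA_1=(\mathcal L-E_1)A_0-\zeta G$ has a periodic solution with $A_1(0,\tau)=0$, because its right side has zero mean in $s$. Then
$$(-\partial_s^2+\mathcal L-E_*)e^{i\lambda s}(A_0+A_1/\lambda)=e^{i\lambda s}\zeta G+O_\delta(\lambda^{-1}),\qquad E_*=\lambda^2+E_1.$$
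Push $J^{-1/2}e^{i\lambda s}(A_0+A_1/\lambda)$ forward to the surface and normalize it, obtaining $\Psi$. For large $\lambda$ the norm before normalization is bounded below independently of $\delta$, since the cylinder passes through $\mathcal C$ only once. We have $\phi\Psi=0$. So for large $\lambda$, (\ref{BL}) gives
\begin{equation}\label{QM}
(P_{p,t}-E_*)\Psi=B^{1/2}(f_0-tf_1)+f_2,
\end{equation}
where $f_1=B^{1/2}\Psi$, the $f_i$ do not depend on $p,t$, and
$$\|f_0\|^2+\|f_1\|^2\le C\delta,\qquad\|f_2\|\le\varepsilon/2 .$$

\textit{Averaging over $p$.} Let $\Pi_{p,t}$ be the spectral projection of $P_{p,t}$ on $[E_*-\varepsilon,E_*+\varepsilon]$. The eigenvalues decrease in $p$, and for almost all $p$ the total speed of those in this interval is $\lambda^2\mathrm{Tr}\,\phi\Pi_{p,t}$. By Weyl's law at most $C_0\lambda^2$ of them ever meet the interval, for large $\lambda$, where $C_0$ depends only on $g$. Hence
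$$\int_0^{p_0}\mathrm{Tr}\,\phi\Pi_{p,t}\,dp\le2C_0\varepsilon .$$
Fix $\varepsilon$ so small that $\mathrm{Tr}\,\phi\Pi_{p,t}<1/(2j)$ on at least three quarters of the parameter rectangle.

\textit{Averaging over $t$.} Fix $p$ and put $R_t=(P_{p,t}-E_*-i\varepsilon)^{-1}$. The function $T(t)=B^{1/2}R_tB^{1/2}$ is bounded and analytic for $\mathrm{Im}\,t\ge0$. Since $\mathrm{Im}\,T(i)\ge T(i)^*T(i)$, we have $\|T(i)\|\le1$. For real $t$ we have $\mathrm{Im}\langle f,T(t)f\rangle=\varepsilon\|R_tB^{1/2}f\|^2$, so Poisson's formula yields
$$\int_1^2\|R_tB^{1/2}f\|^2dt\le5\pi\varepsilon^{-1}\|f\|^2 .$$
If $\Pi_{p,t}=0$, then (\ref{QM}) implies
$$1\le\sqrt2\,\|R_tB^{1/2}f_0\|+2\sqrt2\,\|R_tB^{1/2}f_1\|+\tfrac12 .$$
The set of such $t$ therefore has measure at most $C\delta/\varepsilon$. Fix $\delta$ so that this is less than $1/4$.

Thus for every large $\lambda$ there is a pair $(p,t)$ with $\Pi_{p,t}\ne0$ and $\mathrm{Tr}\,\phi\Pi_{p,t}<1/(2j)$. Let $E$ be an eigenvalue in the interval. On a surface $\Delta_{fg}=f^{-1}\Delta_g$. Hence $\ker(P_{p,t}-E)$ is exactly the $E$-eigenspace of the metric (\ref{NM}), with $p$ replaced by $p\lambda^2/E$. The conformal factor lies between $1$ and $2$, so all normalized eigenfunctions in this space satisfy $\int\phi|\psi|^2<1/j$. Taking $p_0$ small and $\lambda$ large makes the perturbation arbitrarily small. $\square$

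\section{Closing remarks}

As in \cite{ho}, the quantity which forces entropy is a Jacobian. Here it is the expansion $\Theta$ of wave fronts along all orbits, and continuity of the Green bundles is what ties it to the exponents of $\mu$. On the cylinders of Lemma \ref{L2} a front expands during one long visit to $\gamma$ and contracts by the same factor during the next. These orbits have zero exponent although their limit is hyperbolic. The construction uses flat functions in an essential way, and it does not decide the case of real analytic metrics.

\section{Appendix}

\textit{Proof} of Lemma \ref{L1}. Let $\dot Y=S_\infty(\varphi_tv)Y$, $Y(0)=I$. The Jacobi tensor $Y(t)\int_{-T}^t(Y^*Y)^{-1}$ vanishes at $-T$, whence
$$\Big(\int_{-T}^0(Y^*Y)^{-1}dt\Big)^{-1}=S_T(v)-S_\infty(v)\to0 .$$
Thus $(Y^*)^{-1}x$, $x\ne0$, cannot decay exponentially as $t\to-\infty$. By Oseledets' theorem all exponents of $Y$ are nonnegative, for every invariant measure. The Green bundle is Lagrangian, so the other transversal exponents are their negatives. This gives the formula for $\chi$.

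For a continuous cocycle over a compact space the uniform growth rate is the supremum of the top exponents of invariant measures \cite{sc}. Hence $\|Y(-t)\|\le C_\varepsilon e^{\varepsilon t}$ for $t\ge0$. By Dini's theorem $S_r\to S_\infty$ uniformly. The differential of the radial flow preserves $X$ and solves $\dot Y=S_rY$ on $X^\perp$. So Gronwall's inequality gives, within $\{r\ge r_0\}$,
\begin{equation}\label{BK}
\|dF_{-t}\|\le C_\varepsilon e^{\varepsilon t},\qquad t\ge-m .
\end{equation}

The tensors $\nabla r$ and $\nabla^2r$ are bounded. Differentiate $|\nabla r|^2=1$ covariantly $k\ge3$ times and commute the derivatives. The terms containing derivatives of $r$ of order at least $k$ are twice
$$(\nabla_X\nabla^kr)(\xi_1,\dots,\xi_k)+\sum_i\nabla^kr(\xi_1,\dots,\nabla_{\xi_i}X,\dots,\xi_k),$$
which is the Lie derivative $\mathrm{Lie}_X\nabla^kr$. Thus $\mathrm{Lie}_X\nabla^kr$ is a polynomial in $\nabla r,\dots,\nabla^{k-1}r$ and the curvature with its derivatives. Integrate along rays from $r=r_0$, where all derivatives are bounded by compactness of $M$. Then (\ref{BK}) and induction give $|\nabla^kr|\le C_{k,\varepsilon}e^{\varepsilon r}$.

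The commutator $[\mathrm{Lie}_X,\nabla]$ has order zero, with coefficients formed from $X$, $\nabla^2X$ and the curvature. Apply $\nabla^k$ to the equations $X\log\Theta=\Delta r$ and $(\partial_t+X)(f\circ F_{-t})=0$. We get transport equations for the $k$-th derivatives, whose right sides contain only lower derivatives and terms already estimated. Integration with (\ref{BK}) and induction on $k$ finish the proof. $\square$

\medskip
\textit{Proof} of Lemma \ref{L2}. We choose successively a small $\eta$, large $A$ and $N$, and a small $w=1/(2j_0)$ with $Nw\le1$. The constants $c,C,C_i$ do not depend on $A,N,w$.

\textit{1. The hyperbolic part.} Let $M_0$ be the double of a hyperbolic pair of pants with boundary geodesics $\alpha,\beta,\gamma$. Realize the universal cover of the pants as a convex subset of the upper half-plane. Let the imaginary axis, oriented downwards, cover $\gamma$, with deck transformation $z\mapsto qz$, $0<q<1$. Let $\beta_0$ be a lift of $\beta$. Then $\beta_j=q^j\beta_0$ is a semicircle with center $c_j\asymp q^j$ and radius $\rho_j\asymp q^j$, and we may assume $c_j>0$.

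Let $\sigma'$ be the vertical ray descending to the top of $\beta_0$. Let $\sigma$ be the ray which leaves a lift of $\alpha$ orthogonally and tends to $0$. Their projections lie inside the pants, except for the endpoints, and spiral to $\gamma$. Fix $a$ so small that the $2a$-neighborhood of $\alpha$ is a collar which misses $\beta,\gamma,\sigma'$ and meets $\sigma$ only in an initial segment. Remove from $\sigma$ the initial segment of length $a$, and call the new initial point $z_0$.

Let $\Lambda\subset M_0$ be the union of $\sigma,\sigma',\gamma$ and their mirror images, and $\mathcal F$ the compact set of their oriented unit tangents. The reflection preserves the orientation of $\gamma$. Since $\sigma$ tends to $\gamma$ while the reverse of $\sigma'$ tends to $-\gamma$, the set $\mathcal F\cap(-\mathcal F)$ consists of the two normals to $\beta$ at the end of $\sigma'$.

The complete oriented geodesics in $\Lambda$ are $\pm\gamma$ and the two orientations of the double of $\sigma'$. Both of the latter run from $\gamma$ to $-\gamma$. So the only compact chain transitive sets over $\Lambda$ are $\pm\gamma$. Hausdorff limits of closures of recurrent orbits are chain transitive, and a thin collar of $\gamma$ contains no other complete geodesic. Therefore, for small $\eta$, the only recurrent geodesic within distance $\eta$ of $\Lambda$ is $\gamma$.

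\textit{2. A model curve.} For $z$ near $z_0$ let $\Xi_j(z)$ be the ideal endpoint of the ray from $z$ which crosses $\beta_j$ orthogonally, and let $e_j(z)=1-\tanh\mathrm{dist}(z,\beta_j)$. The endpoints $\xi,\xi^*$ of a geodesic orthogonal to $\beta_j$ satisfy $(\xi-c_j)(\xi^*-c_j)=\rho_j^2$. Hence $\Xi_j=c_j+O(q^{2j})$ in $C^\infty$. Put $\Xi_\infty=e_\infty=0$.

Consider a unit speed curve $z(\tau)$ whose normal points to the ideal point $\xi(\tau)$, and let $1-e(\tau)$ be its curvature towards this normal. The normal Jacobi field is $\cosh t-(1-e)\sinh t$. So $e=\nu(z,\xi)\xi'$ with a smooth nonvanishing function $\nu$, and we orient curves so that $\nu>0$. An equidistant curve of $\beta_j$ has $\xi=\Xi_j(z)$ and $e=e_j(z)$.

Define the model curve for small $|\tau|$ by $z(0)=z_0$ and the following prescription of its normal. Put $\xi=0$ for $\tau\le0$ and $\xi=\Xi_j(z)$ on $I_j$. In the gap between $I_{j+1}$ and $I_j$ put
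$$\xi=\ell(\tau)\Xi_j(z)+(1-\ell(\tau))\Xi_{j+1}(z).$$
Here $\ell$ is a fixed smooth step, rescaled to increase strictly from $0$ to $1$ across the gap, with $\ell'\ge\ell_*:=\min(\ell,1-\ell)$. This is a smooth differential equation for $z$, because $\Xi_j$ decays exponentially while the derivatives of $\ell$ grow polynomially in $j$. The function $e$ is flat at $0$.

In a gap let $i\in\{j,j+1\}$ be the index with the larger weight. Then $|\xi-\Xi_i|\asymp\ell_*q^j$ and
$$e=e_i(z)+O(\ell_*q^{2j})+\nu\ell'(\Xi_j-\Xi_{j+1}).$$
The last term is at least $c\ell_*q^j$. Subtract half of it from $e$ in each gap, and call the resulting smooth function $e_*$. Then $e_*<e$ in the gaps and $e_*=e$ elsewhere. For each small $\tau$ there is an index $i\le\infty$, tending to infinity as $\tau\to0$, such that
\begin{equation}\label{ES}
e_*(\tau)\ge e_i(z(\tau))+c\,|\xi(\tau)-\Xi_i(z(\tau))| .
\end{equation}

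\textit{3. The annulus.} For a metric $ds^2+J^2d\tau^2$ put $U=\partial_sJ/J$, so that $K=-\partial_sU-U^2$. We take $U$ odd in $s$ and $J(\pm a,\tau)=1$.

Choose an even function $0\le k\in C_c^\infty(-a,a)$, positive on $[-a/2,a/2]$. Multiplying it by a constant, we arrange that the solution of $U_0'+U_0^2=1-k$, $U_0(0)=0$, has $U_0(a)=-1$. For small $e$ choose a smooth $\bar U(s,e)$, odd in $s$, with $\bar U(s,0)=U_0(s)$, which solves the same equation for $s\ge a/4$ and has $\bar U(a,e)=-1+e$. Take a nonzero even function $0\le\zeta_0\in C_c^\infty(-a/4,a/4)$ and put
$$U_1(s,\tau)=\bar U(s,e(\tau))-N\tau^2s\,\zeta_0(s),\qquad K_1=-\partial_sU_1-U_1^2 .$$
For $\tau=O(w)$ and small $w$ we have $k/2\le K_1+1\le2k$.

Let $b(\tau)=b^0(\tau/w)$, where $b^0\ge0$ is a fixed smooth function which vanishes exactly on $[0,1]$, is monotone on each side of this interval, and equals $1$ outside $(-2,2)$. On a fixed small interval around $\tau=0$ define
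$$K=-1+(1-b)(K_1+1),$$
and find $U$ from $K$ and $U(0,\tau)=0$. By comparison $U$ exists on $[-a,a]$, and $|U-U_1|\le Cb$ for $\tau=O(w)$.

Let $\Gamma$ be the curve with curv%
ature $-U(a,\tau)$ which coincides with the model curve on $[0,w]$. For $|\tau|\ge2w$ its curvature is $-\tanh a$, and it is $O(w)$-close in $C^\infty$ to the curve at distance $a$ from $\alpha$. Joining it to that curve by a cutoff on a fixed scale, we make $\Gamma$ simple and closed, with curvature $-\tanh a+O(w)$ on the added part. For the added values of $\tau$ put $K=-1+m(\tau)k(s)$. The implicit function theorem gives $m=O(w)$ such that $-U(a,\tau)$ is again the curvature of $\Gamma$.

Remove from $M_0$ the annulus between $\Gamma$ and its mirror image, and insert the annulus $\mathcal C$ just constructed. Near $s=\pm a$ both metrics have $K=-1$, and the boundary curvatures match. We get a smooth metric $g_0$ with a reflection symmetry. Let $\mathcal N$ be the set of points of the remaining closed hyperbolic part within distance $\eta$ of $\Lambda$. The segment $\tau=0$ joins $\sigma$ to its mirror image, forming a geodesic which is not recurrent. With step 1 this proves property 2.

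\textit{4. Good segments.} Call a geodesic segment \textit{good} if $\int(\dot f^2-Kf^2)\ge0$ on it for all test functions $f$, with no boundary conditions. A geodesic divided into good segments has no conjugate points. Segments with $K\le0$ are good. So are segments carrying a function $u$ with $\dot u+u^2+K\le0$, downward jumps allowed, which vanishes at the finite endpoints. Indeed, in that case the integral is at least $\int(\dot f-uf)^2$.

The curvature is bounded by $C$, and $K\le-1/2$ outside the box $|\tau|\le2w$, $s\in\mathrm{supp}\,k$. The geodesic equations in $\mathcal C$ are
\begin{equation}\label{GE}
\dot s=\cos\theta,\qquad\dot\tau=J^{-1}\sin\theta,\qquad\dot\theta=-U\sin\theta .
\end{equation}
Call a maximal stay in $\mathcal C$ \textit{axial} if it has a point in the box with $|\sin\theta|\le C_1w$. A nonaxial stay which meets the box can be cut into pieces with lengths between two fixed positive constants. By (\ref{GE}) each piece spends time at most $C/C_1$ in the box. Since $\sup f^2\le C\int(\dot f^2+f^2)$ on a piece, all pieces are good once $C_1$ is large. Fix such a $C_1$.

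An axial stay crosses $\mathcal C$. Oriented so that $s$ increases, it enters in the interior of $R=\{|\tau|,|\theta|\le C_2w\}$ for a suitable $C_2$. All crossings with data in $R$ have $|\tau|,|\theta|\le C_3w$ throughout. These estimates concern bounded times, so they persist for admissible metrics if the $C^2$-neighborhood is small enough.

\textit{5. The tails.} Put
$$\hat e(\tau,\theta)=e_*(\tau)+A(\theta^2+w^2b(\tau)).$$
For a vector leaving $\mathcal C$ with $|\tau|,|\theta|\le C_3w$, its \textit{tail} is the following geodesic segment of length $t_*\le\infty$, where $\tanh t_*=1-\hat e$. By symmetry it suffices to consider tails starting on $\Gamma$. We first draw them in the hyperbolic plane.

Take $i$ from (\ref{ES}), and let $\vartheta$ be the angle between the tail and the perpendicular from $\Gamma(\tau)$ to $\beta_i$ (the ray to $0$ if $i=\infty$). The curvatures of $\Gamma$ and the model curve differ by at most $Cb$. By monotonicity of $b$, their directions differ by at most $Cwb(\tau)$ and their positions by at most $Cw^2b(\tau)$. Hence $|\vartheta|\le|\theta|+Cwb+C|\xi-\Xi_i|$. For large $A$ and small $w$, (\ref{ES}) gives
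$$\hat e\ge e_i(\Gamma(\tau))+cA\vartheta^2 .$$
It follows that
$$t_*\le\mathrm{dist}(\Gamma(\tau),\beta_i),\qquad|\vartheta|\le CA^{-1/2}e^{-t_*}.$$
So the tail does not go beyond $\beta_i$, and its unit tangents stay within $CA^{-1/2}$ of those of the perpendicular. As $w\to0$, the perpendicular becomes uniformly close to $\sigma$ until it descends to height $q^{i/2}$, and to $q^i\sigma'$ afterwards.

We can therefore fix $A$ so that, for small $w$, the tangents of all tails are within $\eta$ of $\mathcal F$. If $\eta$ was chosen small enough, the tails then lie in $\mathcal N$, never return to $\mathcal C$, and never cross $\beta$. For $\tau\in I_j$, $j\ge j_0$, and $\theta=0$, they are the perpendiculars to $\beta_j$ from an equidistant curve. Reflection closes them up, which proves property 1.

Extend each axial stay by its forward and backward tails. If $D_g\ge0$, the extended segment is good. On the first tail $u$ rises as a hyperbolic tangent from $0$ to $1-\hat e(\tau,\theta)$. In $\mathcal C$ it solves the Riccati equation. At the exit it jumps down to $-1+\hat e(\tau_+,\theta_+)$, and on the second tail it rises to $0$. On an infinite tail it equals $\pm1$.

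The extended segments do not overlap. At a common point of a forward and a backward tail the velocity is close to both $\mathcal F$ and $-\mathcal F$. Such a point is near $\beta$, and the geodesic is nearly orthogonal to $\beta$ there. But the forward tail ends no later than this crossing of $\beta$, and the backward tail begins no earlier. The rest of the geodesic consists of nonaxial stays and segments with $K<0$. This proves the implication in property 3.

\textit{6. The crossing estimate.} It remains to show that the Riccati solution stays finite and that property 4 holds. Parametrize a $g_0$-geodesic with data in $R$ by $s$, and let $\tau_0,\theta_0$ be its data at $s=0$. By (\ref{GE}) the derivative $\tau'=d\tau/ds$ has constant sign, and $|\tau'|\asymp|\theta|\asymp|\theta_0|$. Put
$$b_*=\max_{|s|\le a/4}b(\tau(s)),\qquad Q=\theta_0^2+wb_*=O(w).$$
The function $b(\tau(s))$ is first nonincreasing and then nondecreasing. So it is at least $b_*$ on one of the intervals $\pm[a/4,a/2]$, which we call $\mathcal J$. Nonnegativity of $b$ and the second difference at $\tau_0$ give $b(\tau)\le2b(\tau_0)+Cw^{-2}(\tau-\tau_0)^2$. Consequently, along the whole crossing,
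\begin{equation}\label{GL}
w^2b\le CQ,\qquad\hat e\le e_*+CAQ .
\end{equation}

If $U$ were replaced by the odd function $U_1(s,\tau_0)$ in (\ref{GE}) and in $J$, then $\tau'$ would be even. We have $|U-U_1|\le Cb$ and $|\partial_\tau U_1|\le CNw\le C$. Hence
$$|\tau'(s)-\tau'(-s)|\le C|\theta_0|\Big(|\theta_0|+\max_{|s'|\le|s|}b(\tau(s'))\Big).$$
This is $O(Q)$ for $|s|\le a/4$, and $O(Q/w)$ for all $s$ by (\ref{GL}).

Let $W(s)=\exp(2\int_0^sU_1(s',\tau_0)ds')$, an even function. The function $\partial_\tau U_1(s,\tau_0)$ is odd and bounded, and it is $O(w)$ for $|s|\ge a/4$. Therefore $\int W\,\partial_\tau U_1(s,\tau_0)\tau'ds=O(Q)$. Moreover $\partial_\tau^2U_1=-2Ns\zeta_0+O(1)$ and $s(\tau-\tau_0)\tau'\ge cs^2\theta_0^2$. Together these facts give
\begin{equation}\label{GN}
-\int_{-a}^aW\,\partial_\tau U_1(s,\tau(s))\,\tau'\,ds\ge cN\theta_0^2-CQ .
\end{equation}

Define $y(s)$ by $y(-a)=-C_4AQ$ and
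$$y'+2U_1(s,\tau_0)y=Nwb_*\mathbf 1_{\mathcal J}-\partial_\tau U_1(s,\tau(s))\,\tau'-C_4Q ,$$
and put $\underline u=U_1(s,\tau(s))+y$. For fixed $A,N,C_4$ we have $y=O_{A,N,C_4}(w|\theta_0|+Q)$. So $y^2$ and $(U_1(s,\tau(s))-U_1(s,\tau_0))y$ are $o(Q)$ as $w\to0$. It follows that
$$\underline u'+\frac{\underline u^2+K}{\cos\theta}=K-K_1+Nwb_*\mathbf 1_{\mathcal J}-C_4Q+O(\theta_0^2)+o(Q).$$
Since $K-K_1\le-bk/2$, the right side is nonpositive for large $C_4$ and small $w$. By (\ref{GL}), for large $C_4$ the initial value $1-\hat e$ of the Riccati solution is at least $\underline u(-a)$. The solution thus stays above $\underline u$ and is finite, and finiteness persists for admissible metrics.

Finally, the equation for $y$ and (\ref{GN}) give $y(a)\ge(cN-CA)Q$. Using (\ref{GL}) at the exit we obtain
$$D_{g_0}\ge(e-e_*)(\tau_+)+(cN-CA)Q .$$
Fix $N$ with $cN>CA$. Then $D_{g_0}\ge0$. Equality requires $\theta=0$, $b(\tau)=0$ and $e(\tau)=e_*(\tau)$, which means that $(\tau,\theta)\in Z_{j_0}$. $\square$

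\begin{thebibliography}{99}
\bibitem{an} N. Anantharaman, Entropy and the localization of eigenfunctions, Ann. of Math. \textbf{168} (2008), 435--475.
\bibitem{akn} N. Anantharaman, H. Koch, S. Nonnenmacher, Entropy of eigenfunctions, in: New Trends in Mathematical Physics, Springer, 2009, 1--22.
\bibitem{al} N. Anantharaman, M. L\'eautaud, Sharp polynomial decay rates for the damped wave equation on the torus (with an appendix by S. Nonnenmacher), Anal. PDE \textbf{7} (2014), 159--214.
\bibitem{ann} N. Anantharaman, S. Nonnenmacher, Half-delocalization of eigenfunctions for the Laplacian on an Anosov manifold, Ann. Inst. Fourier \textbf{57} (2007), 2465--2523.
\bibitem{as} N. Anantharaman, L. Silberman, A Haar component for quantum limits on locally symmetric spaces, Israel J. Math. \textbf{195} (2013), 393--447.
\bibitem{bbb} W. Ballmann, M. Brin, K. Burns, On surfaces with no conjugate points, J. Differential Geom. \textbf{25} (1987), 249--273.
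\bibitem{bu} K. Burns, The flat strip theorem fails for surfaces with no conjugate points, Proc. Amer. Math. Soc. \textbf{115} (1992), 199--206.
\bibitem{cp} Y. Colin de Verdi\`ere, B. Parisse, \'Equilibre instable en r\'egime semi-classique I, Comm. Partial Differential Equations \textbf{19} (1994), 1535--1563.
\bibitem{ch} J.-M. Combes, P. D. Hislop, Localization for some continuous, random Hamiltonians in $d$ dimensions, J. Funct. Anal. \textbf{124} (1994), 149--180.
\bibitem{es} J.-H. Eschenburg, Horospheres and the stable part of the geodesic flow, Math. Z. \textbf{153} (1977), 237--251.
\bibitem{fm} A. Freire, R. Ma\~n\'e, On the entropy of the geodesic flow in manifolds without conjugate points, Invent. Math. \textbf{69} (1982), 375--392.
\bibitem{gr} L. W. Green, A theorem of E. Hopf, Michigan Math. J. \textbf{5} (1958), 31--34.
\bibitem{ha} A. Hassell, Ergodic billiards that are not quantum unique ergodic, Ann. of Math. \textbf{171} (2010), 605--618.
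\bibitem{ho} A. S. Holevo, The entropy gain of infinite-dimensional quantum channels, arXiv preprint, March 2010.
\bibitem{kl} W. Klingenberg, Riemannian manifolds with geodesic flow of Anosov type, Ann. of Math. \textbf{99} (1974), 1--13.
\bibitem{mu} H. Maassen, J. B. M. Uffink, Generalized entropic uncertainty relations, Phys. Rev. Lett. \textbf{60} (1988), 1103--1106.
\bibitem{no} S. Nonnenmacher, Quantum ergodicity and semiclassical measures: mathematical results, arXiv:2606.12098.
\bibitem{nz} S. Nonnenmacher, M. Zworski, Quantum decay rates in chaotic scattering, Acta Math. \textbf{203} (2009), 149--233.
\bibitem{r1} G. Rivi\`ere, Entropy of semiclassical measures in dimension 2, Duke Math. J. \textbf{155} (2010), 271--335.
\bibitem{r2} G. Rivi\`ere, Entropy of semiclassical measures for nonpositively curved surfaces, Ann. Henri Poincar\'e \textbf{11} (2010), 1085--1116; arXiv:0911.1840.
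\bibitem{sc} S. J. Schreiber, On growth rates of subadditive functions for semiflows, J. Differential Equations \textbf{148} (1998), 334--350.
\bibitem{so} C. D. Sogge, Fourier Integrals in Classical Analysis, Cambridge University Press, 1993.
\bibitem{sbt} D. Sutter, M. Berta, M. Tomamichel, Multivariate trace inequalities, Comm. Math. Phys. \textbf{352} (2017), 37--58.
\bibitem{zw} M. Zworski, Semiclassical Analysis, American Mathematical Society, 2012.
\end{thebibliography}

\end{document}
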